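\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\cyc}{\mathbf c}
\newcommand{\dec}{\mathbf d}
\newcommand{\sld}{\mathfrak s}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Polynomial bounds for iterated cycling and sliding of braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that iterated cycling, decycling and cyclic sliding bring every
$n$-braid of canonical length $\ell$ into a closed orbit within
$P(n)\ell^2$ steps, where $P$ is a polynomial. If the braid is conjugate to a
rigid one, $P(n)\ell$ slidings suffice. Both exponents of $\ell$ are optimal,
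and the closed orbit itself can be superpolynomially long. As a consequence,
the Garside-theoretic test for reducibility runs in time quadratic in $\ell$
and polynomial in $n$.
\end{abstract}

\section{Preliminaries and introduction}

By the Nielsen--Thurston classification \cite{Th,FM}, a braid is periodic,
pseudo-Anosov, or reducible. A non-periodic reducible braid has a
\emph{canonical reduction system} of disjoint curves, which cuts the punctured
disk into periodic and pseudo-Anosov pieces. The \emph{reducibility problem}
asks for the type of a given braid. The algebraic approach to this problem, and
to the conjugacy problem, begins by simplifying the braid with a sequence of
standard conjugations. This paper is about how long that sequence is.

We recall the necessary Garside theory \cite{Ga,EM}. Let $n\ge3$, let
$\sigma_1,\dots,\sigma_{n-1}$ be the Artin generators of $B_n$, and let
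$\Delta$ be the half twist, whose word length is $D=n(n-1)/2$. Write
$u\preceq v$ if $u^{-1}v$ is a positive braid. This is a lattice order on
$B_n$, with meet $\wedge$ and join $\vee$. It is invariant under left
multiplication and under the maps
$$v\mapsto v+k:=v\Delta^k\qquad(k\in\Z).$$
The braids between $1$ and $\Delta$ are the \emph{permutation braids}. Every
braid has a unique left normal form $x=\Delta^px_1\cdots x_r$, in which the
$x_i\ne1,\Delta$ are permutation braids and $x_i=x_ix_{i+1}\wedge\Delta$. We put
$\inf(x)=p$, $\sup(x)=p+r$ and $\ell(x)=r$. We also use the left-invariant
metric
$$\dist(u,v)=\min\{k: u-k\preceq v\preceq u+k\}.$$
If $\dist(u_i,v_i)\le C$ for all $i$, then
$\dist(\bigwedge u_i,\bigwedge v_i)\le C$.

Let $\iota(x)=x\Delta^{-\inf(x)}\wedge\Delta$. The \emph{cycling} $\cyc(x)$ is
the conjugate of $x$ by $\iota(x)$. The \emph{decycling} $\dec(x)$ equals
$\cyc(x^{-1})^{-1}$ up to conjugation by $\Delta$. The \emph{cyclic sliding}
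$\sld(x)$ is the conjugate of $x$ by $\iota(x)\wedge\iota(x^{-1})$ \cite{GG},
and $x$ is \emph{rigid} if this conjugator is trivial. The \emph{super summit
set} $SSS(x)$ consists of the conjugates of $x$ with maximal infimum and minimal
supremum. Its periodic points under $\cyc$ form the \emph{ultra summit set}
$USS(x)$ \cite{Ge}, and those under $\sld$ form the set $SC(x)$ of
\emph{sliding circuits} \cite{GG}. We use the following known facts.
\begin{enumerate}
\item[(G1)] Cycling and sliding never decrease $\inf$ or increase $\sup$. If
$\inf(x)$ is not maximal in the conjugacy class, then $D$ cyclings increase it.
After $D\ell(x)$ slidings, $x$ lies in $SSS(x)$ \cite{BKL,GG}.
\item[(G2)] A rigid braid $y$ lies in $USS(y)$. For $k\ge1$ the power $y^k$ is
rigid, with infimum $k\inf(y)$, supremum $k\sup(y)$, and
$\iota(y^{\pm k})=\iota(y^{\pm1})$. Every pseudo-Anosov braid has a power, of
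exponent at most $D^3$, that is conjugate to a rigid braid \cite{BGG1}.
\end{enumerate}

So the super summit set is reached quickly. No such bound has been available for
$USS(x)$ or $SC(x)$. Finding one is part of the program of Birman, Gebhardt and
Gonz\'alez-Meneses for the conjugacy problem \cite{BGG1,BGG2}.
Gonz\'alez-Meneses and Wiest conjectured that the first repetition in the
sequence $\sld^N(x)$ occurs after a number of steps polynomial in $n$ and
$\ell(x)$, and showed that this would solve the reducibility problem in
polynomial time \cite[Conjecture 3.5]{GW}.

Two partial results concern pseudo-Anosov braids. Ko and Lee
\cite[Theorem 2.1]{KL} stated that for some $L\le2D$, $M\le D^2$ and
$N\le n!\,LM\ell(x)$, the braid $\cyc^N(y^L)$ is rigid for all
$y\in SSS(x^M)$. Calvez \cite{Ca} proved that a pseudo-Anosov braid with a rigid
conjugate becomes rigid after linearly many slidings. His constant depends on
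$n$ in an unknown way, because it comes from the conjugator bound of Masur and
Minsky \cite{MM}. The reducibility problem itself has since been solved with
the curve graph, in polynomial time for fixed $n$ by Bell and Webb \cite{BW} and
uniformly in $n$ by Baroni \cite{Ba}; see also \cite{MSTY}. Those methods do not
address cycling or sliding.

We give bounds that are polynomial in $n$, have the optimal order in $\ell(x)$,
and hold for all braids. They prove the conjecture of \cite{GW} for the time
needed to enter a sliding circuit. The conjecture as literally stated also
bounds the length of the circuit, and that part is false. Our examples show too
that cycling can need quadratically many steps on a pseudo-Anosov $5$-braid. Hence
the linear bound stated in \cite{KL} cannot hold, and we do not use that paper.

Several ideas are borrowed. The link between the order $\preceq$ and winding
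numbers is due to Wiest \cite{Wi}, and we express it with the graded curves of
Khovanov and Seidel \cite{KS}. The triangulations we use are those of
Gu\'eritaud \cite{Gu} and Minsky and Taylor \cite{MT}. The lattice structure of
reducible braids was studied in \cite{LL,Go,CGGW}. The removal and insertion of
loops in Section~4 is the usual proof of transience bounds in max-plus algebra
\cite{HA}, and the last step of that section resembles Willis's tidying
procedure \cite{Wl}.

Section~2 states the theorems and the resulting algorithm, and Sections 3--5
contain the proofs. Throughout, $a\lesssim b$ means that $a\le Q(n)\,b$ for a
polynomial $Q$ that depends on nothing else.

\section{Main theorems and an algorithm for the reducibility problem}

\subsection{Main theorems}
There is a polynomial $P$ for which the next two theorems hold for all $n$.

\begin{thm}\label{thm:1}
If an $n$-braid $x$ is conjugate to a rigid braid, then $\sld^N(x)$ is rigid for
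all $N\ge P(n)\ell(x)$.
\end{thm}

\begin{thm}\label{thm:2}
Let $x$ be any $n$-braid and let $N\ge P(n)\ell(x)^2$. Then $\cyc^N(x)$,
$\dec^N(x)$ and $\sld^N(x)$ are periodic points of $\cyc$, $\dec$ and $\sld$,
respectively. In particular $\sld^N(x)\in SC(x)$, and $\cyc^N(x)\in USS(x)$ if
$x\in SSS(x)$.
\end{thm}

If $x\in SSS(x)$ has a rigid conjugate and $\ell(x)>1$, then all of $USS(x)$ is
rigid \cite[Theorem 3.15]{BGG1}, so $P(n)\ell(x)^2$ cyclings make $x$ rigid.
This is the corrected form of \cite[Theorem 2.1]{KL}, with a polynomial in place
of $n!$. The next theorem shows that the dependence on $\ell(x)$ cannot be
improved.

\begin{thm}\label{thm:3}
For each $\ell\ge5$ there is a pseudo-Anosov $5$-braid $y$ of canonical length
$\ell$, conjugate to a rigid braid and with $y^m\in SSS(y^m)$ for all $m\ge1$,
such that:
\begin{enumerate}
\item $\sld^N(y)$ is not rigid if $N<\ell-3$;
\item $\cyc^N(y^m)\notin USS(y^m)$ if $m\ge1$ and $N<(\ell-1)(\ell-2)$;
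\item the $7$-braid $y'=y\sigma_6^{\ell+1}$ has $\sld^N(y')\notin SC(y')$ if
$N<(\ell-1)(\ell-2)$.
\end{enumerate}
Moreover, for each $m$ there is a $(3m+2)$-braid of canonical length
$O(m\log m)$ that lies on a sliding circuit with at least $3^m$ elements.
\end{thm}

All our estimates are effective, but the degree of $P$ that they give is large,
and we do not determine the best one.

\subsection{Reducibility algorithm}
The following is Calvez's algorithm \cite{Ca}, with $P(n)$ in place of his
unknown constant. A curve is \emph{round} if it is isotopic to a circle, and
\emph{almost round} if a permutation braid makes it round.

\smallskip\noindent
Input: an $n$-braid $x$, as a product of $\ell$ permutation braids and their
inverses.\\
Output: the Nielsen--Thurston type of $x$.
\begin{enumerate}
\item If $x^{n-1}$ or $x^n$ is a power of $\Delta$, answer ``periodic''.
\item For $1\le M\le D^3$, apply $P(n)\ell(x^M)$ slidings to $x^M$. If no result
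is rigid, answer ``reducible''. Otherwise let $z$ be a rigid one.
\item For $1\le k\le n$, test whether $z^k$ preserves an essential round curve.
If $p=\inf(z^k)$ and $q=\sup(z^k)$ are even, test also whether $\Delta^{-p}z^k$
or $z^{-k}\Delta^q$ preserves an essential almost round curve whose interior
strands do not cross. Answer ``reducible'' if a test succeeds, and
``pseudo-Anosov'' otherwise.
\end{enumerate}

Step (2) is correct by (G2) and Theorem~\ref{thm:1}. One of the tests in Step
(3) succeeds for every non-periodic reducible rigid braid
\cite[Theorem 5.16]{GW}, and each takes time $\lesssim\ell$
\cite{BGN}, \cite[Theorem 2.9]{GW}. A normal form costs $\lesssim\ell^2$ and a
sliding costs $\lesssim\ell$ \cite{GG2}. So the algorithm runs in time
$\lesssim\ell^2$. Likewise, by Theorem~\ref{thm:2}, an element of $USS(x)$ or of
$SC(x)$ can be computed in time $\lesssim\ell^3$ for every braid $x$.

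\section{Proof of Theorem \ref{thm:1}}

We show that the braids $x^a+b$ $(a,b\in\Z)$ stay within distance
$\lesssim\ell(x)$ of a sublattice of $B_n$ on which $x$ acts almost as a
translation. This is Proposition~\ref{flat}, and it is needed for both upper
bounds.

\subsection{Graded lines}
Give $S=\mathbb C\setminus\{1,\dots,n\}$ a complete hyperbolic metric of finite
area, and let $\HH$ be its universal cover. Braids act on the left, $\sigma_i$
as a clockwise half twist. A \emph{grading} of a smooth curve in $S$ or $\HH$ is
a continuous function $\theta$ such that the tangent line is the horizontal of
$\mathbb C$ turned clockwise through $\pi\theta$. Since compactly supported
diffeomorphisms of $\mathbb C$ form a contractible group, $B_n$ acts on isotopy
classes of graded curves. The \emph{index} of a transverse intersection point of
graded curves $\gamma$ and $e$ is $\lceil\theta_e-\theta_\gamma\rceil$.

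A \emph{line} is a geodesic of $\HH$ covering a simple closed curve or a simple
arc between cusps. Two lines \emph{cross} if their endpoints are linked in
$\partial\HH$. If they are graded, $\ind(\gamma,e)$ is then the index of their
intersection point. Removing a bigon does not affect other intersections, so
$\ind(\gamma,e)$ is also the index of some intersection point of any transverse
representatives.

Let $\R\to\partial\HH$ be the universal covering, with period $2$. Following
tangent directions out to $\partial\HH$ identifies a grading of a line $\gamma$
with an increasing enumeration $(\gamma_i)_{i\in\Z}$ of the preimages of its
endpoints, and for crossing lines
\begin{equation}\label{eq:ind}
\ind(\gamma,e)=i\iff\gamma_{i-1}<e_0<\gamma_i.
\end{equation}
We call $\gamma_0$ the \emph{height} of $\gamma$. Thus $\ind(\gamma,e)$ is the
difference of the heights, up to an error less than $2$. A lift $h$ of a braid
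to $\HH$ acts on graded lines through a lift to $\R$ of its boundary map. If $h$
has a fixed point in $\partial\HH$, this action is the lift with fixed points
followed by translation by an even integer $\omega(h)$. If $g_c$ is the
primitive deck transformation along a lift of a simple closed curve $c$, then
$\omega(g_c)=\pm2$, because $c$ has turning number $\pm1$.

For $1\le i<n$, let $E$ consist of the segments $[i,i+1]$, graded by $0$, and let
$\Gamma$ consist of the vertical lines $\operatorname{Re}z=i+\frac12$, graded by
$\frac12$. Note that $\Delta E$ is $E$ with its grading raised by one. We write
$u\Gamma$ and $vE$ also for the sets of graded lines covering these arcs.

The next lemma is Wiest's theorem \cite{Wi} in our language. We need its exact
form, so we include a proof, using taut paths as in \cite{To}.

\begin{lem}\label{wiest}
The indices of the crossing pairs $\gamma\in u\Gamma$, $e\in vE$ are exactly the
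integers from $\inf(u^{-1}v)$ to $\sup(u^{-1}v)$.
\end{lem}
\begin{proof}
We may take $v=1$. The universal cover of the configuration space is divided
into chambers, in which the punctures have distinct real parts. They are indexed
by $B_n$, so that vertical lines separating the punctures represent $u\Gamma$ in
the chamber $u$. For each configuration, pull the arcs of $E$ taut, so that they
become polygonal paths with corners at punctures. Inside the chamber $u$ they
are in minimal position with $u\Gamma$, and each segment meets $u\Gamma$. The
indices are therefore the values of $\theta$ on the segments, rounded to the
nearest integer. Since $E$ is an embedded path, $\theta$ jumps by at most $1$
between consecutive segments. So the indices form an interval.

Let $Z$ be the set of $u$ for which no index is negative. When the punctures
move, segments only split or merge, at moments when they are collinear. So
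$\min\theta$ is continuous. On the wall from $u$ to $u\sigma_i$ only one pair of
punctures is vertically aligned, and $\theta$ decreases on the segments that
join them. Hence $u\sigma_i\in Z$ implies $u\in Z$.

Suppose that $u\sigma_i,u\sigma_j\in Z$ with $i\ne j$, and take a generic
configuration on the intersection of the two walls. There
$\min\theta\ge-\frac12$. Suppose that some maximal straight subpath has
$\theta=-\frac12$. If it joins two vertically adjacent punctures, it has
$\theta<-\frac12$ in one of the chambers $u\sigma_i,u\sigma_j$. Otherwise it
passes the middle one of three aligned punctures. The middle puncture moves to
the left of the other two in one of these chambers, and to their right in the
other. So in one of them the subpath bends, and one of its halves has
$\theta<-\frac12$. Both cases are excluded. Hence $\min\theta>-\frac12$, and all
adjacent chambers, including $u(\sigma_i\vee\sigma_j)$, lie in $Z$.

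By induction on the word length of $(u\wedge u')^{-1}(u\vee u')$, the set $Z$ is
closed under joins. It contains $1$ but no $\sigma_i$, so $Z=\{u:u\preceq1\}$.
Shifting by powers of $\Delta$ shows that the least index is $\inf(u^{-1})$. The
mirror image gives the greatest.
\end{proof}

\subsection{Pieces}
Let $f$ be a braid and $\CC$ its canonical reduction system, possibly empty. The
\emph{pieces} are the components of $S\setminus\CC$. Every piece and every curve
returns to itself within $n$ iterations. The first return map of a piece is
either periodic of order at most $n$, or pseudo-Anosov.

Let $Y$ be a pseudo-Anosov piece. Collapsing its boundary curves and filling its
cusps gives a sphere $X$ with marked points. The first return map $\varphi$ is
affine for a singular flat metric on $X$. It stretches the horizontal direction
by $\kappa>1$ and contracts the vertical direction by the same factor. Let
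$\Sigma$ be the set of marked or singular points. The size of $\Sigma$, the
total number of prongs, and the size of any family of pairwise non-crossing
saddle connections are all $\lesssim1$. No saddle connection is horizontal or
vertical. The \emph{time} of a saddle connection of width $w$ and height $h$ is
$\frac12\log_\kappa(w/h)$, so $\varphi$ increases times by $1$. We say
\emph{flatter} for larger time and \emph{steeper} for smaller time.

For a lift $\tilde Y\subset\HH$, let $\tilde X$ be the metric completion of the
universal cover of $X$ minus its marked points. It is a CAT(0) space. Its marked
points have infinite angle and correspond to the cusps and boundary lines of
$\tilde Y$. A lift $\alpha$ of an arc that meets $\tilde Y$ thus determines a
geodesic segment of $\tilde X$ between two marked points. We call this segment
the \emph{trace} of $\alpha$, and we speak of its saddle connections as those of
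$\alpha$. We use the following standard planar fact.
\begin{enumerate}
\item[(P)] Traces that leave a point $o\in\tilde X$ in different directions lead
to endpoints in $\partial\HH$ that are cyclically ordered like those directions.
If $o$ is marked, an endpoint at or behind $o$ counts as the direction at
infinity.
\end{enumerate}
In particular, two lines cross if a saddle connection of one crosses a saddle
connection of the other, that is, meets it transversely at an interior point.
Conversely, if two crossing lines both meet $\tilde Y$, their traces intersect.

Given a triangulation $\T$ of $X$ by saddle connections, call a saddle
connection \emph{$\T$-flat} if it is flatter than every edge, and
\emph{$\T$-steep} if it is steeper than every edge.

\begin{lem}\label{veering}
There are a triangulation $\T$ with vertex set $\Sigma$ and a number
$K\lesssim1$ with the following properties.
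\begin{enumerate}
\item If a $\T$-flat $s$ and a $\T$-steep $s'$ in $\tilde X$ cross the same
lifted edge $\varepsilon$, then they cross each other. The sign of the crossing
depends only on the directions in which they cross $\varepsilon$. The same holds
for every $\varphi^j\T$.
\item Saddle connections whose times differ by more than $K$ cross in $X$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[\S2]{Gu} or \cite[\S\S2--3]{MT}, we can choose $\T$ so that every edge
is a diagonal of an immersed rectangle, with horizontal and vertical sides,
whose interior misses $\Sigma$. If two saddle connections of this kind cross,
the rectangle of the flatter one passes through the other rectangle from side to
side. Hence the relation ``crosses and is flatter than'' is transitive on their
lifts.

(1) Develop into the plane along $\varepsilon=ab$. Unless $s$ and $s'$ meet on
$\varepsilon$, the straight lines containing them bound with $\varepsilon$ a
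closed triangle $\Omega$. Let $abc$ be the triangle of $\T$ on the same side of
$\varepsilon$. After reflecting and rescaling the axes, $a=(0,0)$, $b=(1,1)$,
and $c$ lies above the diagonal. Then $\Omega$ lies below $s$ and to the right
of $s'$, while $b$ lies above $s$ and $a$ lies to the left of $s'$. The point
$c$ is outside the rectangle of $\varepsilon$, so it is higher than $b$ or to
the left of $a$. If $c\in\Omega$, then $s$ is steeper than $bc$ in the first
case, and $s'$ is flatter than $ac$ in the second. So $c\notin\Omega$. Therefore
$s$ and $s'$ either cross in $abc$ or leave it through the same side, and then
we repeat the argument with that side. The process ends with a crossing, whose
sign can be read in the plane.

(2) Gadre and Tsai \cite{GT} proved that a pseudo-Anosov map of a surface of
Euler characteristic $\chi$ has stable translation length at least a universal
constant times $\chi^{-2}$ on the curve graph. (For a sphere with four punctures
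one uses the Farey graph.) Apply this to $\varphi$ on $X\setminus\Sigma$.
Disjoint arcs determine curves at uniformly bounded distance. So there is an
integer $K_1\lesssim1$ such that $\varphi^j\varepsilon$ crosses $\varepsilon'$
for all edges $\varepsilon,\varepsilon'$ and all $j\ge K_1$.

The times of two edges differ by at most $K_1$. Otherwise, with $\varepsilon$
the steeper one, transitivity applied to lifts of $\varepsilon$,
$\varphi^{K_1}\varepsilon$, $\varepsilon'$ would make $\varepsilon$ cross
$\varepsilon'$. Thus all edges of $\T'=\varphi^{K_1+1}\T$ are $\T$-flat. If $s$
is flatter than $s'$ by more than $K=2K_1+3$, we may apply a power of $\varphi$
so that $s'$ is $\T$-steep and $s$ is $\T'$-flat. Then $s'$ crosses an edge
$\varepsilon$ of $\T$, $s$ crosses an edge $\varepsilon'$ of $\T'$, and
$\varepsilon'$ crosses $\varepsilon$. By (1) for $\T$, $s'$ crosses
$\varepsilon'$. By (1) for $\T'$, it crosses $s$.
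\end{proof}

Next let $\tilde c$ be a lift of $c\in\CC$. Its endpoints cut $\partial\HH$ into
two intervals. Give them coordinates $a^+$ and $a^-$ in which $g_c$ is
translation by $1$. A line $\alpha$ crossing $\tilde c$ has endpoints
$a^\pm(\alpha)$ and \emph{twist} $\tw(\alpha)=a^+(\alpha)-a^-(\alpha)$. Two such
lines cross exactly when their differences in $a^+$ and in $a^-$ have opposite
signs. So the twists of disjoint arcs differ by at most $1$.

Consider the first power of $f$ that preserves $c$. A lift of it preserving
$\tilde c$ commutes with $g_c$, so it has a translation number on each side. Let
$\rho_c$ be their difference. Then $k$ returns change twists by $k\rho_c$, up to
an error of $2$. On a periodic side the translation number has denominator at
most $n$. On a pseudo-Anosov side it is the shift of the horizontal prongs at
the marked point of $\tilde c$, divided by the number of such prongs in $X$.
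Hence $\rho_c=0$ or $1\lesssim|\rho_c|$. Since $\CC$ is canonical,
$\rho_c\neq0$ whenever both sides are periodic.

\begin{lem}\label{lip}
Let $\dist(u,v)\le C$, where $C\ge1$. In each pseudo-Anosov piece, the times of
the saddle connections of $u\Gamma$, $uE$, $v\Gamma$ and $vE$ differ by
$\lesssim C$. So do their twists at each curve of $\CC$.
\end{lem}
\begin{proof}
Let $U$ consist of the $n$ upward rays from the punctures. It is disjoint from
$\Gamma$, $E$ and $\sigma_i^{\pm1}U$, and $u^{-1}v$ is a product of
$\lesssim C$ generators and their inverses. So any two of the four systems are
joined by a chain of $\lesssim C$ systems, consecutive ones being disjoint. Each
system in the chain meets every piece and every curve. At each step, times
change by at most $K$ and twists by at most $1$.
\end{proof}

\subsection{Two distance estimates}
The first estimate is the conjugator bound of \cite{MM} for braids, with a
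polynomial constant.

\begin{lem}\label{conj}
Let $x$ be pseudo-Anosov, with $\dist(v,xv)\le\ell$ and $\dist(w,xw)\le\ell$.
Then $\dist(v,x^aw+b)\lesssim\ell$ for some $a,b\in\Z$.
\end{lem}
\begin{proof}
Here $S$ is the only piece. Multiply $v$ and $w$ by powers of $x$ so that the
saddle connections of $v\Gamma$ are $\T$-steep, those of $wE$ are $\T$-flat, and
all their times are within $\lesssim1$ of the times of $\T$.

For a lifted edge $\varepsilon$, let $\mathcal A(\varepsilon)$ and
$\mathcal B(\varepsilon)$ be the sets of lines of $v\Gamma$ and of $wE$,
respectively, that have a saddle connection crossing $\varepsilon$. By Lemmas
\ref{lip} and \ref{veering}(2), for some $j\lesssim1$ a line of $x^jvE$ has a
$\T$-flat saddle connection crossing $\varepsilon$. By Lemma~\ref{veering}(1)
this line crosses every member of $\mathcal A(\varepsilon)$, and by
Lemma~\ref{wiest} the indices lie in $[-j\ell,j\ell]$. So the heights in
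$\mathcal A(\varepsilon)$ differ by $\lesssim\ell$. The same holds for
$\mathcal B(\varepsilon)$, using $x^{-j}w\Gamma$.

Let $\gamma\in v\Gamma$ cross $e\in wE$. Their traces meet. If they meet at a
regular point, then $\gamma\in\mathcal A(\varepsilon')$ and
$e\in\mathcal B(\varepsilon)$ for sides $\varepsilon',\varepsilon$ of one
triangle. Suppose they meet at a vertex $o$. Then they have directions at $o$
that are at most one full turn of $X$ apart. This is clear if $o$ is not marked.
If $o$ is marked, then by (P) a direction of one trace lies between the two
directions of the other. Those two are at most one full turn apart, because a
line does not cross its translates. In either case
$\gamma\in\mathcal A(\varepsilon')$ and $e\in\mathcal B(\varepsilon)$ for sides
of two triangles within one full turn around $o$.

Up to deck transformations there are $\lesssim1$ such pairs
$(\varepsilon',\varepsilon)$. So the indices $\ind(\gamma,e)$ are covered by
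$\lesssim1$ intervals of length $\lesssim\ell$. They form an interval, so
$\ell(v^{-1}w)\lesssim\ell$ by Lemma~\ref{wiest}.
\end{proof}

Let $T_c$ be the Dehn twist about a curve $c$. As in \cite{LL,CGGW},
\begin{equation}\label{eq:round}
w^{-1}c\text{ is round}\iff T_cw\succeq w.
\end{equation}
Indeed, the twist about a round curve is positive. Conversely, suppose that
$T_c$ is positive. Linking numbers show that the strands outside $c$ cross no
strand, while those inside cross each other. So the latter are consecutive, and
$T_c$ fixes the round curve around them. This curve is then disjoint from $c$
and encloses the same punctures, so it is $c$.

\begin{lem}\label{round}
Let $\dist(1,x)\le\ell$, where $\ell\ge1$, and let $\CC$ be the canonical
reduction system of $x$. Then $w^{-1}\CC$ is round for some $w$ with
$\dist(1,w)\lesssim\ell$.
\end{lem}
\begin{proof}
Fix $c\in\CC$ and a graded lift $\tilde c$. Let $\gamma^1,\dots,\gamma^m$ be the
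consecutive lines of $\Gamma$ that cross one period of $\tilde c$. We claim that
the indices $\ind(\gamma^k,\tilde c)$ differ by $\lesssim\ell$. Consecutive ones
differ by at most $1$. So it suffices to divide the $\gamma^k$ into $\lesssim1$
classes such that each class is crossed by a single line of some $x^jE$ with
$j\lesssim1$. Indeed, the heights in such a class differ by $\lesssim\ell$.

Suppose that $c$ borders a pseudo-Anosov piece. The traces of the $\gamma^k$
leave the marked point of $\tilde c$ within one full turn. They do not cross, so
they begin with $\lesssim1$ distinct saddle connections. By Lemmas \ref{lip} and
\ref{veering}(2), each of these is crossed by a saddle connection of some
$x^jE$, $j\lesssim1$. This gives the classes. If instead both sides of $c$ are
periodic, then $1\lesssim|\rho_c|$. So for some $j\lesssim1$ a line of $x^jE$
has twist differing from $\tw(\gamma^1)$ by at least $5$. One of its translates
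under the powers of $g_c$ crosses all the $\gamma^k$. The claim follows.

Draw $c$ nearly taut. By the claim, $\theta$ varies by $\lesssim\ell$ during one
circuit of $c$. The system $T_cE$ is obtained from $E$ by inserting such a
circuit at each intersection with $c$. The remaining parts of $E$ are graded by
$0$ outside $c$ and by $2$ inside. So $|\theta|\lesssim\ell$ on this
representative of $T_cE$. By Lemma~\ref{wiest} there is $\delta\lesssim\ell$
with $\dist(1,T_c)\le\delta$ for all $c\in\CC$.

Suppose that $\dist(v,T_cv)\le\delta$ for all $c\in\CC$, and fix one $c$. Since
$T_c$ has a positive conjugate, (G1) gives $u$ with $T_cu\succeq u$ and
$\dist(u,v)\le D\delta$. So all $T_c^kv$ with $k\ge0$ lie above $v-2D\delta$,
and their meet $v'$ exists. It satisfies $T_cv'\succeq v'$ and
$\dist(v,v')\le2D\delta$. The twists commute, so
$\dist(v',T_{c'}v')\le\delta$ for all $c'\in\CC$, and $T_{c'}v\succeq v$ implies
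$T_{c'}v'\succeq v'$. Start with $v=1$, treat the curves one after another, and
apply \eqref{eq:round}.
\end{proof}

\subsection{A flat near every braid}
For a finite set $I$, give $\R^I$ the coordinatewise order and the maximum norm.
Write $\mathbf 1_J$ for the indicator vector of $J\subset I$, and identify real
numbers with constant vectors. Given $\lambda\in\R^I$, call $\xi\in\R^I$
\emph{admissible} if $\xi_i$ depends only on $\lambda_i$.

\begin{pro}\label{flat}
Let $\dist(1,x)\le\ell$, where $\ell\ge1$. There are a finite set $I$, a vector
$\lambda\in\mathbb Q^I$ whose entries have denominators $\lesssim1$, an integer
$C\lesssim\ell$, and a map $\Phi:\R^I\to B_n$ such that:
\begin{enumerate}
\item $\Phi(\xi\wedge\eta)=\Phi(\xi)\wedge\Phi(\eta)$;
\item $\dist(1,\Phi(0))\le C$, and $\dist(\Phi(\xi),\Phi(\eta))$ differs from
$\|\xi-\eta\|$ by at most $C$;
\item $\dist(x^a\Phi(\xi)+b,\ \Phi(\xi+a\lambda+b))\le C$ for all $a,b\in\Z$ and
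all admissible $\xi$;
\item for all $\xi$ and $i$ there is a positive braid $t$, with
$e=\dist(1,t)\in[1,C]$, such that $\Phi(\xi)t^N=\Phi(\xi+Ne\mathbf 1_{\{i\}})$
for all $N\in\Z$.
\end{enumerate}
\end{pro}
\begin{proof}
Let $L$ be the set of $w$ for which $w^{-1}\CC$ is round. By \eqref{eq:round} it
is a sublattice of $B_n$, invariant under $x$ and under $\pm1$. By
Lemma~\ref{round} we may assume that $1\in L$, after conjugating $x$ and
enlarging $\ell$ by a factor $\lesssim1$.

Each piece $Y$ is now a round disk with $n_Y\ge2$ holes, which are punctures or
round disks. An element of $L$ is obtained by cabling from unique components in
the groups $L_Y=B_{n_Y}$, and these components are arbitrary. A cabled braid is
positive exactly when its components are. So $L=\prod L_Y$ as a lattice, $+1$
acts on every factor, and $\dist$ is the maximum of the distances in the factors
(compare \cite{LL,Go}). The braid $x$ maps $L_Y$ isomorphically to $L_{xY}$. A
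power $x^m$ preserving $Y$ acts on $L_Y$ as left multiplication by a braid
$y\in B_{n_Y}$ of the same type as $Y$. Below we choose $m\lesssim1$, the same
for all pieces in an orbit of $x$. Then $\dist(1,y)\lesssim\ell$.

If $Y$ is periodic, choose $m$ with $y=\Delta^p$. Give $Y$ one coordinate $i$,
with $\lambda_i=p/m$, and put $\Phi_Y(\xi)=\Delta^{2\lfloor\xi_i/2\rfloor}$.

If $Y$ is pseudo-Anosov, use (G2) to choose $m$ such that some $w_Y^{-1}yw_Y$ is
rigid, with even infimum $p$ and even supremum $q$. This braid is in the super
summit set, so $|p|,|q|\lesssim\ell$. Replacing $w_Y$ by $y^aw_Y+b$ preserves
rigidity. So by Lemma~\ref{conj} we may assume that $\dist(1,w_Y)\lesssim\ell$.
Put
$$A=y\Delta^{-p},\qquad B=y^{-1}\Delta^q,\qquad e=q-p,$$
so that $AB=BA=\Delta^e$. Give $Y$ two coordinates $i,j$, with $\lambda_i=q/m$
and $\lambda_j=p/m$, and put
$$\Phi_Y(\xi)=A^{\lfloor\xi_i/e\rfloor}B^{\lfloor\xi_j/e\rfloor}w_Y.$$
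Let $\Phi=(\Phi_Y)_Y$.

By rigidity and (G2), $A^aw_Y\wedge B^bw_Y=w_Y$ for $a,b\ge0$. Also
$w_Y^{-1}A^aB^bw_Y$ has infimum $e\min(a,b)$ and supremum $e\max(a,b)$ for all
$a,b\in\Z$. This gives (1) and (2).

For (3), consider the factor $L_Y$ and write $a=ma'+a''$ with $0\le a''<m$. In
the pseudo-Anosov case the map $x^{ma'}+b$ is $A^{a'}$ followed by $+(pa'+b)$,
and $+e$ is $AB$. So it translates the coordinates by $ma'\lambda+b$, up to an
error $\lesssim\ell$. The same is clear in the periodic case. The map $x^{a''}$
carries $A$ and $B$ to the corresponding maps of the piece $x^{a''}Y$, on which
$\xi$ has the same coordinates. It moves $\Phi(0)$ by $\lesssim\ell$, and
$\|a''\lambda\|\lesssim\ell$. This proves (3).

For (4), take the positive braid $w_Y^{-1}Aw_Y$, $w_Y^{-1}Bw_Y$ or $\Delta^2$ of
$B_{n_Y}$, according to the coordinate. Let $t$ be its cable along the round
system $\Phi(\xi)^{-1}\CC$, with all other components trivial. The holes of $Y$
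are permuted as by $x^{\pm m}$ or not at all, so permuted holes contain equal
numbers of punctures. Hence $t^N$ is the cable of the $N$-th power.
\end{proof}

Cycling and sliding have the following common form. Let $\mathcal G$ be a set of
at most three maps $g(v)=x^av+b$, and put
$$F(v)=\bigwedge_{g\in\mathcal G}g(v).$$
Suppose that $v^{-1}xv$ has infimum $p$ and supremum $q$. Then
$F(v)^{-1}xF(v)$ is its cycling if $\mathcal G=\{v+1,\ xv-p\}$, and its sliding
if $\mathcal G=\{v+1,\ xv-p,\ x^{-1}v+q\}$.

For a map $h(v)=x^av+b$ put $[h]=a\lambda+b\in\R^I$, and let
$\mu=\bigwedge_{g\in\mathcal G}[g]$. These maps $h$ are commuting lattice
automorphisms. So $F^k$ is the meet of the products $h=g_1\cdots g_k$ with
$g_j\in\mathcal G$, which we call its \emph{terms}. The meet of their vectors
$[h]$ is $k\mu$. By Proposition~\ref{flat},
\begin{equation}\label{eq:coarse}
\dist(F^k(1),\Phi(k\mu))\le2C\qquad(k\ge0).
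\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By (G1) we may assume that $x\in SSS(x)$, and the case $\ell(x)=0$ is trivial.
Multiplying by a central power of $\Delta$, we may assume that
$\dist(1,x)\le2\ell(x)$. Let $F$ describe sliding. If $w^{-1}xw$ is rigid, then
$F(w)=w$. Since $F$ does not increase distances, the sequence $F^k(1)$ is
bounded. So $\mu=0$ by \eqref{eq:coarse} and Proposition~\ref{flat}(2). Hence
$$1\preceq F(1)\preceq F^2(1)\preceq\cdots\preceq\Delta^{3C}.$$
Each strict step adds at least one letter, so the sequence is constant after
$3CD\lesssim\ell(x)$ steps.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

In general $F^k(1)$ is unbounded, and \eqref{eq:coarse} only keeps it near the
flat. To prove exact periodicity we extend the sequence infinitely far
backwards. The main tool is Proposition~\ref{pump} on powers of positive braids.

Let $\T$ be a translate $\varphi^j\T$ of the triangulation of
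Lemma~\ref{veering}. A \emph{gate} of $\T$ is a co-oriented lifted edge, or a
corner of a lifted triangle labeled incoming or outgoing. For a gate $G$, let
$\mathcal F(G)$ be the set of oriented $\T$-flat saddle connections that cross
the edge in the given direction, or that end or start in the corner. A saddle
connection \emph{blocks} $G$ if it crosses all members of $\mathcal F(G)$ with
the same sign.

\begin{lem}\label{gate}
If a $\T$-steep $s'$ crosses an oriented $\T$-flat $s$, then
$s\in\mathcal F(G)$ for some gate $G$ blocked by $s'$.
\end{lem}
\begin{proof}
Take a triangle containing the crossing point. If $s$ and $s'$ cross a common
side, use that side and Lemma~\ref{veering}(1). Otherwise, their crossing is
forced by the sides and vertices through which they enter and leave the
triangle. The $\T$-flat directions form an arc containing the direction of no
side. So there is a vertex $a$ such that every $\T$-flat saddle connection
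entering the triangle crosses the side opposite $a$. Besides this, $s$ crosses
one other side or has an end in the corner at $a$. Let $G$ be this side or
corner. All members of $\mathcal F(G)$ then enter and leave the triangle as $s$
does.
\end{proof}

A graded line \emph{passes} $G$ if one of its saddle connections is in
$\mathcal F(G)$, and it \emph{blocks} $G$ if one of them blocks $G$. If
$\alpha,\alpha'$ pass $G$ and $\beta,\beta'$ block it, then
\begin{equation}\label{eq:rect}
\ind(\beta,\alpha)-\ind(\beta,\alpha')=\ind(\beta',\alpha)-\ind(\beta',\alpha').
\end{equation}
To see this, orient the lines so that all four crossings have the same sign. The
forward endpoints of $\alpha$ and $\alpha'$ then lie in the same arc of the
complement of the endpoints of $\beta$ and $\beta'$. By \eqref{eq:ind}, both
sides vanish for a suitable grading of $\alpha'$, and regrading changes them
equally.

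\begin{pro}\label{pump}
For every integer $C\ge1$ there are $N_0\lesssim C$ and $p\ge1$ with the
following property. If $t$ is positive, $\dist(1,t)\le C$ and
$\dist(1,v)\le C$, then
$$t^{N+p}v\wedge\Delta^C=t^Nv\wedge\Delta^C\qquad\text{for all }N\ge N_0.$$
\end{pro}
\begin{proof}
Fix $u$ with $\dist(1,u)\le C$. A \emph{crossing at step $N$} is a crossing pair
$\gamma\in u\Gamma$, $e\in t^NvE$. It is \emph{bad} if its index is negative.
Since $t^Nv\succeq\Delta^{-C}$ for $N\ge0$, Lemma~\ref{wiest} shows that
\begin{equation}\label{eq:low}
\text{every crossing has index at least }-2C.
\end{equation}
It also shows that $u\preceq t^Nv$ exactly when step $N$ has no bad crossing. So
it suffices to prove that a bad crossing at a step $N\ge N_0$ gives one at every
step $N'\ge N_0$ with $N'\equiv N\pmod p$. All periods found below are
$\lesssim1$, and $p$ is a common multiple of them.

We use the pieces of $t$. For $0\le s<n$ we have $\dist(u,t^sv)\lesssim C$. So
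by Lemma~\ref{lip} we can choose $N_1\lesssim C$, and a translate $\T$ of the
triangulation in each pseudo-Anosov piece, such that the following hold for
$N\ge N_1$.
\begin{enumerate}
\item[(a)] The saddle connections of $u\Gamma$ are $\T$-steep, and those of
$t^NvE$ are $\T$-flat.
\item[(b)] If $\rho_c\ne0$, and the sides of $\tilde c$ are named so that
$\rho_c>0$, then $\tw(e)-\tw(\gamma)\ge C+2$ for all $\gamma\in u\Gamma$ and
$e\in t^NvE$ crossing $\tilde c$.
\end{enumerate}
Let $(\gamma,e)$ be a bad crossing at step $N\ge N_0$, where $N_0\ge N_1$ will
be chosen below.

\smallskip
\emph{Case 1: a saddle connection $s'$ of $\gamma$ crosses a saddle connection
$s$ of $e$ in some lifted piece $\tilde Y$.}
Choose $J\lesssim1$ such that $t^J$ preserves $Y$ and acts on $X$ by a map
$\psi$ for which all edges of $\psi\T$ are $\T$-flat. Put $\T_k=\psi^k\T$. Write
$N=N_2+MJ$ with $N_1\le N_2<N_1+J$. Then $s$ is $\T_M$-flat. Orient it.

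We construct gates $G_k$ of $\T_k$ such that $s'$ blocks $G_0$ and
\begin{equation}\label{eq:chain}
\mathcal F(G_0)\supset\mathcal F(G_1)\supset\dots\supset\mathcal F(G_M)\ni s.
\end{equation}
Lemma~\ref{gate} gives $G_0$. If $G_k$ is an edge, it is $\T_{k+1}$-steep and
crosses $s$, and Lemma~\ref{gate} gives $G_{k+1}$. If $G_k$ is a corner, let
$G_{k+1}$ be the corner of $\T_{k+1}$ containing the same end of $s$. The
$\T_{k+1}$-flat directions in this corner form an arc that meets no edge of
$\T_k$, so they all lie in $G_k$. Conversely, given any chain \eqref{eq:chain}
of any length, a line passing its last gate crosses $\gamma$.

The lifts of the powers of $t^J$ that preserve $\tilde Y$ act on the gates of
all the $\T_k$, with $m\lesssim1$ orbits. A \emph{loop} is a stretch
$G_k,\dots,G_{k'}$ of the chain, with $k<k'$, such that $G_{k'}=hG_k$ for one of
these lifts $h$. Its length is $k'-k$. Every stretch of length $m$ contains a
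loop. If $\alpha$ passes $G_k$ and $\beta$ blocks $G_k$, then $h\alpha$ passes
$G_k$ and $h^{-1}\beta$ blocks it. So by \eqref{eq:rect} the \emph{weight}
$$\ind(\beta,h\alpha)-\ind(\beta,\alpha)
=\ind(h^{-1}\beta,\alpha)-\ind(\beta,\alpha)$$
of the loop depends on neither $\alpha$ nor $\beta$.

We \emph{delete} the loop by applying $h^{-1}$ to $G_{k'},\dots,G_M$ and $e$,
and joining the result to $G_0,\dots,G_k$. We \emph{repeat} it by applying $h$
to $G_k,\dots,G_M$ and $e$, and joining the result to $G_0,\dots,G_{k'}$. Each
operation gives a new chain and a new crossing with $\gamma$. The value of $M$
decreases or increases by the length of the loop, and the index by its weight.
Loops that do not overlap this one keep their lengths and weights.

By \eqref{eq:low}, no loop has negative weight. If $M\ge2Cm$, the chain contains
$2C$ non-overlapping loops of length at most $m$. One of them has weight zero,
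since otherwise deleting them all would contradict \eqref{eq:low}. Let $j\le m$
be its length, and keep it. Any stretch of length $jm$ contains $j$
non-overlapping loops, and some nonempty family of these has total length
divisible by $j$. Delete such families until the stretches before and after the
chosen loop are shorter than $jm$. The crossing remains bad, and $M$ is replaced
by some $M'<2m^2+m$ with $M'\equiv M\pmod j$. Repeating the chosen loop now
gives bad crossings at all steps $N'\equiv N\pmod{jJ}$ beyond $N_2+M'J$. This
settles Case 1 for a suitable $N_0\lesssim C$.

\smallskip
\emph{Case 2: no saddle connections of $\gamma$ and $e$ cross.}
The lifted pieces met by both lines form a nonempty finite path in the tree dual
to the lifts of $\CC$. By (a) the two lines share no saddle connection. So in
each pseudo-Anosov piece of this path their traces meet in exactly one point,
which is a vertex.

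Suppose that both lines cross a lift $\tilde c$ with $\rho_c>0$, and put
$\delta^\pm=a^\pm(e)-a^\pm(\gamma)$. We cannot have both $\delta^+>C$ and
$\delta^-<-C$. In that case both lines $g_c^{\pm C}e$ would cross $\gamma$, with
indices $\ind(\gamma,e)\pm2C$, contrary to \eqref{eq:low}. Call the side $+$
\emph{safe} if $\delta^-\ge-C$, and the side $-$ \emph{safe} if $\delta^+\le C$.
Direct each such edge of the path away from a safe side. These edges cut the
path into blocks, and some block is a sink. For this block, the far side of each
adjacent directed edge is safe.

If the block contains a periodic piece, choose one, and let $h$ be a lift of a
power $t^j$ that fixes its limit set pointwise. Otherwise choose a piece of the
block, let $o$ be the point where the traces meet, and let $h$ be a lift of a
power $t^j$ that fixes $o$ and all prongs at $o$. In both cases we can take
$1\le j\lesssim1$.

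Let $r$ be an integer with $N+rj\ge N_1$. We claim that neither endpoint $\eta$
of $e$ moves past an endpoint of $\gamma$ when $h^r$ is applied. Follow $e$ from
the chosen periodic piece, or from $o$, towards $\eta$. There are three
possibilities.
\begin{itemize}
\item The line ends at a cusp fixed by $h$. Then there is nothing to prove.
\item It leaves along a saddle connection, from a vertex whose prongs are fixed
by $h$. By (a), the directions of $e$ and $h^re$ lie in the same arc of
$\T$-flat directions, and this arc contains no direction of $\gamma$. The claim
follows from (P).
\item It crosses a lift $\tilde c$ fixed by $h$, and $h$ has translation number
zero on the near side. If $\gamma$ does not cross $\tilde c$, then $\gamma$ has
no endpoint on the far side and we are done. Suppose that it does. If
$\rho_c=0$, the far piece belongs to the block and is pseudo-Anosov. Then $h$
fixes the prongs at its marked point, and the previous argument applies. If
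$\rho_c\ne0$, the far side is safe; say it is the side $+$. The map $h^r$ changes
$a^-$ by less than $1$, so $\delta^->-C-1$ for both $e$ and $h^re$. By (b),
$\delta^+>0$ for both, as claimed. The side $-$ is symmetric.
\end{itemize}
By the claim and \eqref{eq:ind}, $(\gamma,h^re)$ is a crossing at step $N+rj$,
with index $\ind(\gamma,e)+r\omega(h)$. Letting $r\to\infty$ in \eqref{eq:low}
gives $\omega(h)\ge0$. If $N_0\ge N_1+2Cj$, we may also take $r=-2C$, which
gives $\omega(h)\le0$. So there are bad crossings at all steps $N'\ge N_1$ with
$N'\equiv N\pmod j$.
\end{proof}

An \emph{ideal} is a nonempty subset of $B_n$ that is closed under joins and
under passing to smaller elements. We identify a braid $v$ with the ideal
$\{u:u\preceq v\}$. Then $\preceq$ is inclusion and $\wedge$ is intersection,
and $\dist$ and the maps $x^av+b$ extend to ideals. An ideal that is bounded
above is a braid, because intervals are finite. A strictly monotone chain of
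ideals between $\Pi$ and $\Pi+k$ has at most $kD$ steps. Indeed, the meet with a
large braid turns any finite such chain into a strictly monotone chain of braids
between some $u$ and $u+k$.

Let $x$, $\ell$, $C$ and $\Phi$ be as in Proposition~\ref{flat}. If some
coordinates of $\xi$ equal $+\infty$, define $\Phi(\xi)$ as the union of the
ideals $\Phi(\xi\wedge H)$, $H\in\R$. Properties (1) and (3) of that proposition
remain true.

\begin{lem}\label{extend}
There is $W\lesssim\ell^2$ with the following property. Let $J\subset I$, and
let $\xi$ equal $+\infty$ on $J$ and $0$ elsewhere. Then there is an ideal $\Pi$
with $\dist(\Pi,\Phi(\xi))\le C$ such that
$$\Pi\wedge b=1\wedge b\qquad\text{for }\ b=\Phi(-W\mathbf 1_J)+3C.$$
\end{lem}
\begin{proof}
Take $N_0$ and $p$ from Proposition~\ref{pump} for the constant $3C$, and put
$W=N_0C$. Suppose that $\eta\ge0$, that $w=\Phi(\eta)$, and that
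$\dist(w,v)\le C$. For $i\in J$ take $t$ and $e$ as in
Proposition~\ref{flat}(4), and put $\bar t=wtw^{-1}$. Let $H$ be any positive
multiple of $p$. Apply Proposition~\ref{pump} to $w^{-1}v$, and multiply on the
left by $wt^{-N_0}$. This gives
$$\bar t^Hv\wedge(wt^{-N_0}+3C)=v\wedge(wt^{-N_0}+3C).$$
Here $wt^{-N_0}=\Phi(\eta-N_0e\mathbf 1_{\{i\}})\succeq\Phi(-W\mathbf 1_J)$. So
$\bar t^Hv\wedge b=v\wedge b$, and $\bar t^Hv$ is within $C$ of
$\Phi(\eta+He\mathbf 1_{\{i\}})$.

Start from $v=1$ and $\eta=0$, and do this once for each $i\in J$. We obtain
braids $v_H$ with $v_H\wedge b=1\wedge b$. They lie within $C$ of points
$\Phi(\eta_H)$, where $\eta_H$ vanishes off $J$ and tends to $+\infty$ on $J$ as
$H\to\infty$. Pass to a subsequence along which, for every $u\in B_n$, the
statement $u\preceq v_H$ is eventually true or eventually false. Let $\Pi$ be
the set of $u$ for which it is eventually true.
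\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Decycling reduces to cycling of $x^{-1}$, and the case $\ell(x)=0$ is trivial.
By (G1), after $D\ell(x)$ steps the infimum is constant under cycling, and the
infimum and supremum are constant under sliding. So we may assume that the
$k$-th iterate of $x$ is $F^k(1)^{-1}xF^k(1)$, with $F$ as in Section~3. As
before we may take $\dist(1,x)\le\ell=2\ell(x)$.

For $g\in\mathcal G$ let $J_g=\{i:[g]_i>\mu_i\}$, and let $\xi_g$ and $\Pi_g$ be
the vector and the ideal of Lemma~\ref{extend} for $J=J_g$. The vector $\xi_g$
is admissible. The map $g^{-1}F$ is a meet of automorphisms, one of which is the
identity, so the ideals $(g^{-1}F)^m\Pi_g$ decrease with $m$. Every term $h$ of
$(g^{-1}F)^m$ has $[h]\ge0$ off $J_g$. So by Proposition~\ref{flat} all these
ideals are within $2C$ of $\Phi(\xi_g)$. Hence they are constant for
$m\ge4CD$. Call their final value $\Lambda_g$. Then
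$$F\Lambda_g=g\Lambda_g,\qquad F^m\Pi_g=g^m\Lambda_g\quad(m\ge4CD).$$
In the same way, $g^k\Lambda_g$ is within $2C$ of $\Phi(\xi_g+k[g])$ for every
$k\in\Z$. Put
$$u_k=\bigwedge_{g\in\mathcal G}g^k\Lambda_g\qquad(k\in\Z).$$
Each $i\in I$ lies outside some $J_g$, so the meet of the vectors $\xi_g+k[g]$
is $k\mu$. Thus $u_k$ is a braid within $2C$ of $\Phi(k\mu)$, and
$F(u_k)=u_{k+1}$ for all $k\in\Z$.

We show that $F^k(1)=u_k$ for large $k$. Put $b_k=\Phi(k\mu)+2C$ and
$k_1=\lceil k/3\rceil$. Both $F^k(1)$ and $u_k$ lie below $b_k$. Every term $h$
of $F^k$ contains some $g$ at least $k_1$ times. On $J_g$, the positive numbers
$[g]_i-\mu_i$ have denominators $\lesssim1$. So there is $k_0\lesssim\ell^2$
such that for $k\ge k_0$ we have $k-k_1\ge4CD$ and
$$k\mu-[h]\le k_1(\mu-[g])\le-W\mathbf 1_{J_g}.$$
Then $h^{-1}(b_k)\preceq\Phi(-W\mathbf 1_{J_g})+3C$, and Lemma~\ref{extend}
gives $h(1)\wedge b_k=h(\Pi_g)\wedge b_k$. The terms that contain $g$ at least
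$k_1$ times are precisely the terms of $g^{k_1}F^{k-k_1}$. Therefore
$$F^k(1)=b_k\wedge\bigwedge_{g\in\mathcal G}g^{k_1}F^{k-k_1}\Pi_g
=b_k\wedge u_k=u_k\qquad(k\ge k_0).$$

Finally put $y_k=u_k^{-1}xu_k$. By Proposition~\ref{flat}, $\dist(u_k,xu_k)$ is
bounded independently of $k\in\Z$, so the $y_k$ lie in a finite set. The
conjugator $u_k^{-1}u_{k+1}$ is a meet of braids $y_k^a\Delta^b$, with exponents
given by $\mathcal G$. So $y_{k+1}$ is a fixed function of $y_k$. A two-sided
orbit of a function in a finite set is periodic. For $k\ge k_0$, $y_k$ is the
$k$-th iterate of $x$, which is therefore a periodic point.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}

The example is a heap of pieces in the sense of \cite{GM}. It has two loosely
coupled parts, of periods $\ell$ and $\ell-1$, and the faster part gains only
one row in each period.

Consider a positive word written as a product of syllables $\sigma_i^a$, and
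place the letters of each syllable in consecutive rows. Call $\sigma_{i\pm1}$
the neighbors of $\sigma_i$. Assume the following.
\begin{enumerate}
\item[(i)] A syllable begins after the last row of every earlier syllable in the
same generator, and not before the last row of any earlier syllable in a
neighbor.
\item[(ii)] A syllable that does not begin in the top row begins in the last row
of some earlier syllable in a neighbor.
\end{enumerate}
Let $z_k$ be the product of the letters of row $k$, in the order of the word. By
(i), the word equals $z_0z_1\cdots$ up to commutations. Each $z_k$ is a product
of distinct generators, hence a permutation braid. If $\sigma_i$ is a prefix of
$z_{k+1}$, then by (ii) this letter is not the first of its syllable, and by (i)
$\sigma_i$ is a suffix of $z_k$. So $z_0z_1\cdots$ is in left normal form.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let
$$x=\sigma_1^{\ell}\sigma_4^{\ell-1}\sigma_3^2\sigma_2^2\in B_5.$$
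It is conjugate to $(\sigma_1^\ell\sigma_3^2)(\sigma_2^2\sigma_4^{\ell-1})$. In
the hyperelliptic double cover this lifts to a product of two positive
multitwists along a filling chain of curves. In Thurston's construction
\cite{Th}, the product has trace $2-\nu$, where $\nu\ge2\ell>4$ is the
Perron--Frobenius eigenvalue of the weighted intersection matrix. So $x$ is
pseudo-Anosov.

Put $r_{-1}=-1$ and $r_j=\max\{j(\ell-1)+\ell-2,\ j\ell\}$ for $j\ge0$. In the
infinite word $xxx\cdots$, let the syllables
$\sigma_1^\ell,\sigma_4^{\ell-1},\sigma_3^2,\sigma_2^2$ of copy number $j\ge0$
begin in the rows
$$j\ell,\qquad r_{j-1}+1,\qquad r_j,\qquad j\ell+\ell-1.$$
Conditions (i) and (ii) hold. In particular, $\sigma_3^2$ begins in the last row
of the preceding $\sigma_4^{\ell-1}$ if $j\le\ell-2$, and in that of the
preceding $\sigma_2^2$ if $j\ge\ell-2$.

Put $Z_k=z_0\cdots z_{k-1}$. Each letter lies in a later row than the
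corresponding letter of the previous copy. So for $m\ge1$ we have
$Z_{k+1}\preceq x^mZ_k\preceq Z_{k'}$ when $k'$ is large. Hence $Z_k^{-1}x^mZ_k$
is positive, with infimum $0$ and first factor $z_k$, and its cycling is
$Z_{k+1}^{-1}x^mZ_{k+1}$. For large $k$ the rows have period $\ell$, and
$Z_k^{-1}xZ_k=z_k\cdots z_{k+\ell-1}$ is rigid, with infimum $0$ and supremum
$\ell$.

For $0\le j\le\ell-3$ let
$$y_j=\sigma_1^{\ell-1}\sigma_4^{\ell-2-j}\sigma_3^2\sigma_2^2\sigma_1
\sigma_4^{j+1},\qquad y=y_0=Z_1^{-1}xZ_1.$$
Let the six syllables begin in the rows $0$, $0$, $\ell-3-j$, $\ell-2$,
$\ell-1$, $\ell-2-j$. Then (i) and (ii) hold, so $y_j$ has infimum $0$ and
supremum $\ell$. By (G2), $y^m\in SSS(y^m)$ for all $m\ge1$. For $j\le\ell-4$,
the first factor of $y_j$ is $\sigma_1\sigma_4$ and the last is
$\sigma_2\sigma_1$. So sliding conjugates $y_j$ by $\sigma_4$ and gives
$y_{j+1}$. This proves (1).

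If $\cyc^N(y^m)$ is a periodic point of $\cyc$, then the sequence $z_k$ is
periodic from $k=N+1$ on, necessarily with period $\ell$. For large $k$,
$\sigma_3$ occurs only in the rows $k\equiv0,1\pmod\ell$. But it also occurs in
the row
$$r_{\ell-3}+1=(\ell-1)(\ell-2)\equiv2\pmod\ell.$$
So $N\ge(\ell-1)(\ell-2)$, which proves (2).

The remaining statements use an observation from \cite{Go}: sliding can act on a
shorter component as cycling. Let $z\in B_n$ be a positive braid on the first
$n-2$ strands, and let $r>\sup(z)$. The first factor of $z\sigma_{n-1}^r$ is
$\iota(z)\sigma_{n-1}$ and its last factor is $\sigma_{n-1}$. Hence
$$\sld(z\sigma_{n-1}^r)=\cyc(z)\sigma_{n-1}^r.$$
Taking $z=y$ shows that (3) follows from (2).

Finally, for $a\ge3$ the $3$-braid $\sigma_2\sigma_1^a\sigma_2$ is rigid. Its
normal form consists of $\sigma_2\sigma_1$, then $a-2$ factors $\sigma_1$, then
$\sigma_1\sigma_2$. So its cycling orbit has exactly $a$ elements. Let $z$
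consist of $m$ such braids side by side, where $a$ runs over the first $m$ odd
primes $a_1<\dots<a_m$. Take $n=3m+2$ and $r=a_m+1=O(m\log m)$. Then
$z\sigma_{n-1}^r$ lies on a sliding circuit with $a_1\cdots a_m\ge3^m$ elements.
\end{proof}

\end{document}
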